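\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\newcommand{\Aset}{\mathbb{A}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Pset}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\stat}[2]{\medskip{\sc #1}\quad{\it #2}\par\smallskip}
\newcommand{\pf}{{\sc Proof}\quad}

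\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\footnotesize Group Theory/\textit{Théorie des groupes}\\
(Ergodic Theory/\textit{Théorie ergodique})}

\vspace*{1cm}

\noindent{\LARGE\bfseries Measure equivalence for $\PSL_n$\\[4pt] over global fields}

\bigskip
\noindent\hrulefill
\begin{list}{}{\leftmargin 2cm\rightmargin 1.5cm\labelwidth 2cm}
\item[{\bf Abstract.}] {\small We classify the groups $\PSL_n(K)$, $K$ a global field, up to measure equivalence. A complete invariant is $n$ together with the adele ring of $K$ if $n\geq3$, and with the number of complex places if $n=2$. For $n\geq 3$ the class of $\PSL_n(\Qset)$ contains no other countable simple group, and no finitely generated group.}

\item{\bf\emph{Équivalence mesurée pour $\PSL_n$ sur les corps globaux}}

\item[{\bf Résumé.}] {\small\it Nous classifions les groupes $\PSL_n(K)$, $K$ un corps global, à équivalence mesurée près. Un invariant complet est formé de $n$ et de l'anneau des adèles de $K$ si $n\geq3$, ou du nombre de places complexes si $n=2$. Pour $n\geq3$, la classe de $\PSL_n(\Qset)$ ne contient aucun autre groupe simple dénombrable, ni aucun groupe de type fini.}
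\end{list}
\noindent\hrulefill

\head{Version Française Abrégée}

Notons $\sim$ l'équivalence mesurée au sens de Gromov. Soit $K$ un corps global, d'anneau d'adèles $\Aset_K$. Le groupe $\PSL_n(K)$ est un réseau du produit restreint des groupes $\PSL_n(K_v)$. En prenant une limite inductive de couplages, on voit que sa classe est très grande.

\medskip
{\sc Théorème 1.} Pour chaque place $v$, soit $\Lambda_v$ un réseau de $\PSL_n(K_v)$, cocompact et sans torsion si $v$ est finie. Alors $\PSL_n(K)\sim A\times\bigoplus_v\Lambda_v$ pour tout groupe dénombrable moyennable $A$.

\medskip
En revanche, tout couplage ergodique entre deux tels produits restreints met leurs places en bijection. Il en résulte la classification suivante.

\medskip
{\sc Théorème 2.} Soient $K$, $L$ des corps globaux et $n,m\geq2$. On a $\PSL_n(K)\sim\PSL_m(L)$ si et seulement si $n=m\geq3$ et $\Aset_K\cong\Aset_L$, ou bien $n=m=2$ et $K$, $L$ ont le même nombre de places complexes.

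\medskip
{\sc Théorème 3.} Soient $K$ un corps de nombres, $n\geq3$, et $\Lambda$ un groupe dénombrable tel que $\Lambda\sim\PSL_n(K)$. Alors $\Lambda$ n'est pas de type fini. Si $\Lambda$ est simple, il est isomorphe à $\PSL_n(L)$, où $L$ est un corps de nombres tel que $\Aset_L\cong\Aset_K$.

\head{1. Introduction}

Let $G$ and $\Lambda$ be unimodular groups. A \emph{coupling} of $G$ with $\Lambda$ is a standard measure space $(\Omega,\vol)$ with commuting measure preserving actions of the two groups, such that $\Omega\cong G\times Y$ as a $G$-space and $\Omega\cong\Lambda\times X$ as a $\Lambda$-space, where $X$ and $Y$ have finite measure. Here each group carries Haar measure and acts on itself by translation. When a coupling exists the groups are \emph{measure equivalent}, and we write $G\sim\Lambda$. This is an equivalence relation, compatible with finite products. A lattice is equivalent to its ambient group, and almost every ergodic component of a coupling is a coupling; see \cite{BFS}.

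Now let $K$ be a global field with adele ring $\Aset_K$, and let $n\geq2$. For a place $v$ put $G_v=\PSL_n(K_v)$, the image of $\SL_n(K_v)$ in $\PGL_n(K_v)$. For finite $v$ let $U_v$ be the image of $\SL_n(\fo_v)$. Let $G=G(n,K)$ be the restricted product of the $G_v$ with respect to the $U_v$. It is the quotient of $\SL_n(\Aset_K)$ by its compact centre, so it contains $\PSL_n(K)$ as a lattice. We write $G=G_v\times G^v$, and $G_S=\prod_{v\in S}G_v$ for finite $S$.

The problem of classifying groups up to measure equivalence goes back to Gromov \cite{Gr}. For a lattice in a simple Lie group of higher rank, Zimmer \cite{Z} showed that the Lie algebra is an invariant. Furman \cite{F1} showed that every countable group in the class is again a lattice, up to finite groups; see \cite{F2} for other local fields. Monod and Shalom \cite{MS} matched the factors of finite products of negatively curved groups. The group $\PSL_n(K)$ falls outside these results, since $G$ has infinitely many non-compact factors and is not compactly generated. For number fields the topological group of adelic points is known to determine the adele ring \cite{CK}, but as far as we know the measure equivalence problem for the groups $\PSL_n(K)$ has remained open.

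We solve it in Theorem 2. We first construct couplings as direct limits, and find that Furman's theorem fails for $\PSL_n(K)$. We then show that a Zariski dense unbounded representation of any group coupled to $G$ is governed by a single place. This gives the classification. Together with property (T) for the finite products $G_S$, it also determines the simple groups in the class when $K$ is a number field and $n\geq3$ (Theorem 3). We do not describe the whole class.

All topological groups below are second countable and locally compact. Identities between measurable maps are meant almost everywhere. Isomorphisms of adele rings are topological.

\head{2. Direct limits of couplings}

\stat{Lemma 1.}{For $i\geq1$ let $G_i$ be a unimodular group, $U_i$ a compact open subgroup, and $\Lambda_i$ a discrete subgroup acting freely on $G_i/U_i$ with $k_i<\infty$ orbits. Then the restricted product of the $(G_i,U_i)$ is measure equivalent to $\bigoplus_i(\Lambda_i\times\Zset/k_i)$.}

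\pf Give $U_i$ and $C_i=\Zset/k_i$ measure $1$. Choose $g_{i,c}\in G_i$, for $c\in C_i$, so that $G_i$ is the disjoint union of the sets $\lambda g_{i,c}U_i$ with $\lambda\in\Lambda_i$, $c\in C_i$. On $\Omega_i=G_i\times C_i$ let $\Lambda_i\times C_i$ act by left translation, and let $G_i$ act by right translation on the first factor. The set
\[D_i=\bigcup_{c\in C_i}g_{i,c}U_i\times\{c\}\]
has measure $1$ and is a fundamental domain for $\Lambda_i\times C_i$. The map $(g,c)\mapsto(g_{i,c}g,c)$ is an automorphism of the $G_i$-space $\Omega_i$ which carries $U_i\times C_i$ onto $D_i$.

Let $\Omega$ be the ascending union of the measure spaces
\[\Omega_1\times\dots\times\Omega_j\times\prod_{i>j}D_i .\]
The group $\bigoplus(\Lambda_i\times C_i)$ acts on $\Omega$ with fundamental domain $\prod D_i$. The restricted product has a commuting action, and the automorphisms above identify $\Omega$ with the product of this group and the probability space $\prod C_i$. So $\Omega$ is a coupling.

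\medskip

For finite $v$ the group $G_v$ has cocompact lattices \cite{BH}. They are residually finite and have finitely many conjugacy classes of finite subgroups, so they are virtually torsion-free.

\stat{Theorem 1.}{For each place $v$ let $\Lambda_v$ be a lattice in $G_v$, cocompact and torsion-free if $v$ is finite. Then $\PSL_n(K)\sim A\times\bigoplus_v\Lambda_v$ for every countable amenable group $A$.}

\pf Lemma 1, applied at the finite places, gives $G\sim C\times\bigoplus\Lambda_v$ with $C$ locally finite. Each $\Lambda_v$ has a proper subgroup $\Lambda'_v$ of finite index. Lemma 1, applied to the discrete groups $\Lambda_v$ with trivial $U_i$, gives
\[\bigoplus\Lambda_v\sim C'\times\bigoplus\Lambda'_v\]
with $C'$ infinite and locally finite. All infinite countable amenable groups are measure equivalent \cite{OW}, so $A\times C'\sim C'$. Hence $A\times\bigoplus\Lambda_v\sim\bigoplus\Lambda_v$ for every $A$, and in particular for $A=C$.

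\medskip

Suppose $n=2$. For finite $v$ the group $\Lambda_v$ acts freely and cocompactly on a tree, so it is isomorphic to a subgroup of finite index in the free group $F_2$. For real $v$ we may take $\Lambda_v=F_2$. Apply Lemma 1 once more, with $G_i=F_2$. If $K$ has $r$ complex places we get
\begin{equation}\label{two}
\PSL_2(K)\sim\PSL_2(\Zset[i])^{r}\times\bigoplus_{j=1}^\infty F_2 .
\end{equation}

\head{3. Cocycles}

Let $k$ be a local field, $\bH$ an absolutely simple adjoint $k$-group, and $H=\bH(k)$. Representations of $\bH$ are finite dimensional and $k$-rational. We write $\Gr(W)$ for the space of all subspaces of a representation $W$, and call it a Grassmannian. Since $H$ is Zariski dense in $\bH$, its only Zariski closed normal subgroups are $1$ and $H$. A non-trivial morphism $\bH\to\PGL(W)$ has finite kernel, so it is proper on $k$-points. We fix a non-trivial irreducible representation $W_0$.

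Let $\Prob^*(W)$ be the set of probability measures on $\Pset(W)$ which give mass zero to every proper subspace. The next lemma is essentially due to Furstenberg; see \cite[3.2]{Z}.

\stat{Lemma 2.}{{\rm(a)} If $\cK\subset\Prob^*(W)$ is compact then so is the set of $h\in\PGL(W)$ with $h\cK\cap\cK\neq\emptyset$.

{\rm(b)} A probability measure on $\Pset(W)$ or $\Gr(W)$ which is invariant under a Zariski dense unbounded subgroup $\Delta$ of $H$ is carried by the fixed points of $H$.}

\pf (a) Otherwise there are $h_j\to\infty$ and $\nu_j\in\cK$ with $\nu_j\to\nu\in\cK$ and $h_j\nu_j\to\nu'\in\cK$. We may suppose that matrices representing the $h_j$ converge to a non-zero singular matrix. Its kernel is $\nu$-null, so $\nu'$ is carried by its image. This is absurd.

(b) By the Plücker embedding it is enough to treat $\Pset(W)$. Remove the part of the measure carried by the fixed points, and suppose that the remainder $\nu$ is not zero. Among the subspaces of positive mass take those of least dimension, and among these the ones of greatest mass. They are finite in number and are permuted by $\Delta$. As $\bH$ is connected, each of them is $\bH$-invariant. Let $W'$ be one. The restriction of $\nu$ to $\Pset(W')$ is a multiple of an element of $\Prob^*(W')$, so by (a) the image of $\Delta$ in $\PGL(W')$ is bounded. But $H\to\PGL(W')$ is non-trivial, hence proper. This is a contradiction.

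\medskip

For the rest of this section $\Omega$ is an ergodic coupling of $G=G(n,K)$ with a unimodular group $\Lambda$, and $\sigma:\Lambda\to H$ is a continuous homomorphism with Zariski dense unbounded image.

Let $N$ be a closed subgroup of $G$ and $E$ a Borel $H$-space. An \emph{$N$-section} of $E$ is an $N$-invariant measurable map $f:\Omega\to E$ such that $f(\lambda\omega)=\sigma(\lambda)f(\omega)$. The group $H$ is an $H$-space by left translation. Write $\Omega=\Lambda\times X$. Then $G$ acts ergodically on $X$, preserving a probability measure $\mu$, and the cocycle of the coupling composed with $\sigma$ is a cocycle $c:G\times X\to H$. Restricting to $X$, we identify $N$-sections with maps $f:X\to E$ such that $f(gx)=c(g,x)f(x)$ for $g\in N$.

A $G$-section of $\Prob(\Gr(W))$ descends to $Y=G\backslash\Omega$, and its average over $Y$ is invariant under $\sigma(\Lambda)$. So Lemma 2(b) gives:

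\medskip\noindent
$(*)$\quad\emph{The values of a $G$-section of $\Prob(\Gr(W))$ are carried by the fixed points of $H$. In particular $\Prob(\Pset(W_0))$ has no $G$-section.}
\medskip

The factors $G_v$ need not be ergodic on $X$, so we need Zimmer's algebraic hull without ergodicity; compare \cite{FMW}. The use of normalisers in Lemmas 3 and 4 follows the method of Margulis and Zimmer, as developed in \cite{BF}.

\stat{Lemma 3.}{To each closed subgroup $N$ of $G$ one can attach a measurable family $(M^N_x)_{x\in X}$ of Zariski closed subgroups of $H$ with the following properties.

{\rm(a)} $M^N_x$ fixes $f(x)$ for every $N$-section $f$ of a Grassmannian, and it is the common stabiliser of the $f_j(x)$ for some sequence $f_j$ of such sections.

{\rm(b)} If $N'$ normalises $N$ then $M^{N'}_x$ normalises $M^N_x$.

{\rm(c)} If $N$ is normal in $G$ then either $M^N_x=1$ almost everywhere or $M^N_x=H$ almost everywhere.

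{\rm(d)} If $M^N_x=1$ on an $N$-invariant set then $H$ has an $N$-section over that set.}

\pf Write $k[\bH]$ as an ascending union of finite dimensional subspaces $R_j$, each invariant under conjugation. Given a countable family of $N$-sections of Grassmannians, let $M_x$ be the common stabiliser of their values at $x$. Let $I_j(x)$ be the space of functions in $R_j$ which vanish on $M_x$. It is measurable in $x$, because $M_x$ has a dense sequence of measurable selections. Taking a countable union of families, we find one which maximises $\int\dim I_j\,d\mu$ for all $j$ at once. Adjoining a further section then changes no $I_j$, and so does not change $M_x$. This proves (a).

Property (a) determines $M^N_x$ almost everywhere. An element $g$ which normalises $N$ transports $N$-sections to $N$-sections, so
\[M^N_{gx}=c(g,x)M^N_xc(g,x)^{-1}.\]
Thus each $I_j$ is an $N'$-section of $\Gr(R_j)$, and (b) follows from (a). By $(*)$ we have $M^G_x=H$. So if $N$ is normal then $M^N_x$ is normal in $H$, and (c) follows by ergodicity.

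For (d), the Noetherian property lets us split the set into countably many $N$-invariant pieces, on each of which a finite tuple $f=(f_1,\dots,f_s)$ has trivial stabiliser. The $H$-orbits in a product of Grassmannians are locally closed (\cite[3.1.3]{Z}, \cite[Appendix]{BZ}), so they have a Borel transversal. Write $f(x)=\psi(x)t(x)$, with $\psi(x)\in H$ and $t(x)$ in the transversal. Then $\psi$ is an $N$-section of $H$.

\stat{Lemma 4.}{There is exactly one place $v$ such that $H$ has a $G^v$-section.}

\pf Let $G$ act on $X\times H$ by $g(x,h)=(gx,c(g,x)h)$. This action preserves the product measure and commutes with right translation by $H$, and the two actions together are ergodic. Call a place $v$ \emph{bounded} if $L^2(X\times H)$ contains a non-zero $G_v$-invariant vector.

We first show that some place is unbounded. Suppose not. For each $v$, the essential union of the supports of the non-negative $G_v$-invariant functions in $L^2$ is invariant under $G\times H$, so it is conull. Hence the projection onto the $G_v$-invariant vectors takes non-zero non-negative functions to non-zero non-negative functions. Composing finitely many of these projections, we get a non-zero $G_S$-invariant vector for each finite $S$. By the same argument on supports, there is a $G_S$-invariant $f\in L^2$ which is positive almost everywhere. Normalising $f(x,\cdot)^2$ gives a $G_S$-section of $\Prob(H)$, and an orbit map turns it into a $G_S$-section of $\Prob(\Pset(W_0))$.

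The measurable maps $X\to\Prob(\Pset(W_0))$ form a weak* compact set on which $G$ acts continuously by means of $c$. Every $G_S$ has a fixed point, so by compactness there is a common one. The union of the $G_S$ is dense in $G$, so this is a $G$-section, contrary to $(*)$.

Now let $v$ be unbounded. Let $a\in G_v$ be represented by a diagonal matrix whose entries have distinct absolute values, and put $N=\langle a\rangle$. The unipotent elements contracted by $a$ or $a^{-1}$ generate $G_v$. By Mautner's lemma, $L^2(X\times H)$ has no non-zero $N$-invariant vector. We claim that
\[1\neq M^N_x\neq H\quad\text{for almost all }x.\]
If $\psi$ is an $N$-section of $H$ over a set of positive measure, and $C$ is a compact neighbourhood of $1$ in $H$, then $1_C(\psi(x)^{-1}h)$ is a non-zero $N$-invariant vector. So $M^N_x\neq1$ by Lemma 3(d).

Since $N$ is amenable, there is an $N$-section $\nu$ of $\Prob(\Pset(W_0))$. Suppose that $\nu_x\in\Prob^*(W_0)$ on a set of positive measure. Choose a compact $\cK\subset\Prob^*(W_0)$ which contains $\nu_x$ on a set of positive measure. The set
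\[\{(x,h):h^{-1}\nu_x\in C\cK\}\]
is $N$-invariant and has positive measure. By Lemma 2(a), each of its fibres over $X$ lies in a translate of one compact set. So it has finite measure, which is impossible.

Thus almost every $\nu_x$ charges a proper subspace. Take the charged subspaces of least dimension, and among these the ones of greatest mass. This gives an $N$-equivariant finite set of proper non-zero subspaces of $W_0$. If there are $s$ of them, of dimension $e$, the product of their Plücker vectors spans a line in $\mathrm{Sym}^s(\wedge^eW_0)$, and this line determines the set. The line is not fixed by $H$, because $\bH$ is connected and $W_0$ is irreducible. Applying Lemma 3(a) on each invariant set where $(s,e)$ is constant, we get $M^N_x\neq H$. The claim is proved.

So $M^N_x$ is not normal in $H$. As $G^v$ centralises $N$, Lemma 3(b) gives $M^{G^v}_x\neq H$. By (c) and (d), $H$ has a $G^v$-section. Finally, if $H$ has a $G^u$-section $\psi$ then the vector $1_C(\psi(x)^{-1}h)$ shows that all places other than $u$ are bounded. Therefore $u=v$.

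\medskip

Let $v$ and the $G^v$-section $\psi$ be as in Lemma 4. Let $X_v$ be the space of ergodic components of $G^v$ on $X$. Then $G_v$ acts ergodically on $X_v$. For $g\in G_v$, the function
\begin{equation}\label{b}
b(g,\omega)=\psi(g\omega)^{-1}\psi(\omega)
\end{equation}
is invariant under $\Lambda\times G^v$, so it defines a cocycle $b:G_v\times X_v\to H$.

\stat{Lemma 5.}{Suppose $n\geq3$. There are a continuous field embedding $\varphi:K_v\to k$, a $k$-isomorphism $\theta:\PGL_n\to\bH$ and a measurable map $\Psi:\Omega\to H$ such that, with $d=\theta\circ\varphi:G_v\to H$,
\[\Psi(g\lambda\omega)=\sigma(\lambda)\Psi(\omega)d(g_v)^{-1}\qquad(g\in G,\ \lambda\in\Lambda).\]}

\pf If $f$ is a $b$-equivariant map on $X_v$ then $\psi f$ is a $G$-section. A bounded subgroup of $H$ preserves a probability measure on $\Pset(W_0)$. By Chevalley's theorem, a proper algebraic subgroup fixes a line which $H$ does not fix. So by $(*)$, $b$ is not cohomologous to a cocycle with values in a subgroup of either kind.

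The cocycle superrigidity theorem says that such a cocycle, over an ergodic probability preserving action of $\SL_n(K_v)$ with $n\geq3$, is cohomologous to a continuous homomorphism $d:\SL_n(K_v)\to H$. This is due to Zimmer \cite{Z}; for arbitrary local fields see \cite[Theorem 10.3]{BF}. Write $b(g,z)f(z)=f(gz)d(g)$ and put $\Psi=\psi f$. The formula follows.

The image of $d$ is Zariski dense, by what we have just shown about $b$. By Borel and Tits \cite[Theorem A]{BT}, a homomorphism $\SL_n(K_v)\to H$ with Zariski dense image has the form $\theta\circ\varphi$, for a field embedding $\varphi$ and a $k$-isomorphism $\theta$. Restricting to a root subgroup shows that $\varphi$ is continuous.

\head{4. The classification}

\stat{Theorem 2.}{Let $K$, $L$ be global fields and $n,m\geq2$. Then $\PSL_n(K)\sim\PSL_m(L)$ if and only if one of the following holds:

{\rm(a)} $n=m\geq3$ and $\Aset_K\cong\Aset_L$;

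{\rm(b)} $n=m=2$, and $K$ and $L$ have the same number of complex places.}

\pf In case (a) the two groups are lattices in the same group. In case (b) they are equivalent by (\ref{two}).

Conversely, let $\Omega$ be an ergodic coupling of $G=G(n,K)$ with $G'=G(m,L)$. For a place $w$ of $L$, apply Lemma 4 to the projection $G'\to\PGL_m(L_w)$. We get a place $\alpha(w)$ of $K$ and a map $\psi_w:\Omega\to\PGL_m(L_w)$ which is $G'_w$-equivariant and invariant under $G^{\alpha(w)}\times G'^w$. Multiplying $\psi_w$ on the right by a Borel function of its class modulo $G'_w$, we may suppose that it takes values in $G'_w$. In the same way, for each place $v$ of $K$ we get a place $\beta(v)$ of $L$ and a map $\chi_v:\Omega\to G_v$ which is $G_v$-equivariant and invariant under $G^v\times G'^{\beta(v)}$.

Let $v=\alpha(w)$, and suppose that $\beta(v)\neq w$. Both $\psi_w$ and $\chi_v$ descend to $G^v\backslash\Omega\cong G_v\times Y$, where $G'_w$ acts preserving the measure. If $C$ is a compact neighbourhood of $1$ in $G_v$, the subset $\chi_v^{-1}(C)$ of this space has finite positive measure and is $G'_w$-invariant. Then $\psi_w$ pushes its measure forward to a finite invariant measure on the non-compact group $G'_w$. This is absurd. So $\beta\alpha$ is the identity, and by symmetry $\alpha$ and $\beta$ are inverse bijections.

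Suppose $n\geq3$. By Lemma 5, $m=n$ and $K_{\alpha(w)}$ embeds continuously in $L_w$. By symmetry $L_w$ embeds continuously in $K_{\alpha(w)}$. Two such local fields are isomorphic: compare degrees over $\Rset$ or $\Qset_p$ in characteristic zero, and residue fields in positive characteristic. The isomorphisms preserve the rings of integers, so $\Aset_K\cong\Aset_L$. The case $m\geq3$ is the same.

Suppose $n=m=2$, and let $v=\alpha(w)$. Let $Z$ be the space of ergodic components of $G^v\times G'^w$ on $\Omega$, with its measure class. Using $\psi_w$ as the $G'_w$-coordinate on $\Omega\cong G'\times X$, we get $Z\cong G'_w\times X_v$. By (\ref{b}), an element $g\in G_v$ acts by
\[(h,z)\mapsto(h\,b(g,z)^{-1},gz).\]
So the product measure is invariant under $G_v\times G'_w$. In the same way $\chi_v$ identifies $Z$ with the product of $G_v$ and a finite measure space, and gives a second invariant measure in the same class. By ergodicity the two measures are proportional. So $Z$ is a coupling and $G_v\sim G'_w$.

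If $v$ is not complex then $G_v\sim F_2$. A lattice in $\PSL_2(\Cset)$ has vanishing first $\ell^2$-Betti number, so by Gaboriau's theorem \cite{Ga} it is not measure equivalent to $F_2$. Hence $\alpha$ matches the complex places.

\medskip

For example, $\PSL_2(\Qset)\sim\PSL_2(\mathbb{F}_p(T))$ for every $p$. For $n\geq3$ the class of $\PSL_n(K)$ determines the zeta function of $K$. Among function fields the zeta function is a complete invariant, since its Euler product records exactly the residue fields. Among number fields the class does not determine $K$, since there are non-isomorphic number fields with isomorphic adele rings \cite{Ko}.

\head{5. Simple groups and finitely generated groups}

In this section $K$ is a number field, $n\geq3$, and $\Omega$ is an ergodic coupling of $G=G(n,K)$ with a countable group $\Lambda$. Note that $\Lambda$ is infinite.

Let $p$ be a place of $\Qset$. Put $G_{(p)}=\prod_{v|p}G_v$, and write $g_p$ for the component in $G_{(p)}$ of $g\in G$. Let $\cG_p$ be the automorphism group of the $\Qset_p$-Lie algebra $\fg_p=\bigoplus_{v|p}\mathfrak{sl}_n(K_v)$. It contains $G_{(p)}$ as an open normal subgroup. The quotient is built from automorphisms of $K\otimes\Qset_p$, graph automorphisms and the groups $K_v^\times/K_v^{\times n}$, so its order is bounded independently of $p$.

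The only probability measure on $\cG_p$ which is invariant under conjugation by $G_{(p)}$ is the point mass at $1$. To see this, let $E\subset\End(\fg_p)$ be the span of its support, and let $a\in G_v$ be as in the proof of Lemma 4. Conjugation by $a$ is semisimple, so by Poincaré recurrence $\langle a\rangle$ acts boundedly on $E$. The unipotent elements contracted by $a^{\pm1}$ therefore act trivially on $E$, and they generate $G_v$. But an automorphism of $\fg_p$ which commutes with $G_{(p)}$ is trivial.

The passage from self-couplings to a homomorphism in the next proof is Furman's \cite{F1}, in the form given in \cite{BFS}.

\stat{Lemma 6.}{There are a homomorphism $\rho_p:\Lambda\to\cG_p$ and a measurable map $\Phi_p:\Omega\to\cG_p$ such that $\Phi_p(g\lambda\omega)=g_p\Phi_p(\omega)\rho_p(\lambda)^{-1}$.}

\pf We first show that every coupling $\Sigma$ of $G$ with itself has a map $F:\Sigma\to\cG_p$ with
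\[F((g,g')s)=g_pF(s){g'_p}^{-1}.\]
Let $\Sigma$ be ergodic. By Lemma 5 and the proof of Theorem 2, there are a permutation $\alpha$ of the places above $p$, isomorphisms $d_w=\theta_w\circ\varphi_w:G_{\alpha(w)}\to G_w$, and maps $\Psi_w:\Sigma\to\PGL_n(K_w)$ with
\[\Psi_w((g,g')s)=g_w\Psi_w(s)d_w(g'_{\alpha(w)})^{-1}.\]
The $d_w$ together define an element $\delta\in\cG_p$, and we take $F=(\Psi_w)_{w|p}\cdot\delta$. In general, the existence of $F$ means that the cocycle of $\Sigma$, projected to $\cG_p$, is cohomologous to $g'\mapsto g'_p$. Two cocycles which are cohomologous over almost every ergodic component are cohomologous \cite{FMW}. So $F$ exists for every $\Sigma$.

Take $\Sigma=\Lambda\backslash(\Omega\times\Omega)$, and regard $F$ as a $\Lambda$-invariant map on $\Omega\times\Omega$. The map
\[F(\omega_1,\omega_2)F(\omega_2,\omega_3)F(\omega_1,\omega_3)^{-1}\]
descends to the finite measure space $\Lambda\backslash(\Omega\times Y\times Y)$. The action of $G$ on $\omega_1$ changes it by conjugation, so it is equal to $1$. For a generic $\omega_0$, put $\Phi_p=F(\cdot,\omega_0)$. This map is $G$-equivariant, and $F(\omega_1,\omega_2)=\Phi_p(\omega_1)\Phi_p(\omega_2)^{-1}$. Since $F$ is $\Lambda$-invariant, $\Phi_p(\lambda\omega)^{-1}\Phi_p(\omega)$ is a constant $\rho_p(\lambda)$. It is then immediate that $\rho_p$ is a homomorphism.

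\medskip

If $\Lambda$ is simple then $\rho_p(\Lambda)\subset G_{(p)}$ for every $p$. If $\Lambda$ is finitely generated it has only finitely many subgroups of each finite index. So we can arrange the same inclusions by passing to a subgroup of finite index and to an ergodic component of $\Omega$. \emph{We assume these inclusions from now on.}

By ergodicity the class of $\Phi_p$ modulo $G_{(p)}$ is constant. After translating $\Phi_p$ on the right and conjugating $\rho_p$, we obtain for each place $v$ of $K$ a homomorphism $\rho_v:\Lambda\to G_v$ and a map $\Phi_v:\Omega\to G_v$ with
\begin{equation}\label{phi}
\Phi_v(g\lambda\omega)=g_v\Phi_v(\omega)\rho_v(\lambda)^{-1}.
\end{equation}
The image of $\mu$ is a $G_v$-invariant probability measure on $G_v/\overline{\rho_v(\Lambda)}$. So $\rho_v(\Lambda)$ is unbounded. By Chevalley's theorem and Lemma 2(b), it is also Zariski dense in $\PGL_n$. Put $t_v=\tr\Ad\rho_v:\Lambda\to K_v$. By Burnside's theorem an absolutely irreducible linear group with bounded traces is bounded. So $t_v$ is unbounded.

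\stat{Lemma 7.}{Let $\sigma:\Lambda\to H=\bH(k)$ be as in Section 3. Then $\sigma=\theta\circ\varphi\circ\rho_v$ for a place $v$, a continuous embedding $\varphi:K_v\to k$ and a $k$-isomorphism $\theta:\PGL_n\to\bH$. In particular $\tr\Ad\sigma=\varphi\circ t_v$.}

\pf Take $v$, $d$ and $\Psi$ from Lemma 5, and put $\Theta=\Psi\cdot d(\Phi_v)$. Then $\Theta$ descends to $Y$, and
\[\Theta(\lambda y)=\sigma(\lambda)\Theta(y)d(\rho_v(\lambda))^{-1}.\]
The distribution of $\Theta(y)\Theta(y')^{-1}$ on $Y\times Y$ is invariant under conjugation by $\sigma(\Lambda)$. Apply Lemma 2(b) to $W=\End(\mathrm{Lie}\,\bH)$. Since $\bH$ has no centre and no non-trivial characters, this distribution is the point mass at $1$. So $\Theta$ is constant, and we absorb it into $\theta$.

\medskip

We now use the Galois conjugation argument of Margulis; see \cite[Chapter 6]{Z}. Let $\sigma:\Lambda\to\PGL_n(\Cset)$ have Zariski dense image, and let $\tau$ be an automorphism of $\Cset$. If some value of $\tau\circ\tr\Ad\sigma$ has modulus greater than $n^2$ then $\tau\sigma$ is unbounded. By Lemma 7, the Zariski dense unbounded homomorphisms to $\PGL_n(\Cset)$ have at most $[K:\Qset]$ different trace functions. This has two consequences.

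(i) \emph{The values of $\tr\Ad\sigma$ are algebraic.} Indeed a transcendental number has infinitely many conjugates of modulus greater than $n^2$.

(ii) \emph{If $v_0$ is an infinite place then the values of $t_{v_0}$ generate a number field.} Indeed, choose a value $t$ with $|t|>n^2$. It is algebraic by (i), and the field has at most $[K:\Qset]$ embeddings in $\Cset$ which fix $t$.

\stat{Lemma 8.}{Let $S$ be a finite set of places. There are a finitely generated subgroup $\Lambda_1$ of $\Lambda$ and a $(G_S\times\Lambda_1)$-invariant set $\Omega_1\subset\Omega$ such that $\Lambda_1\backslash\Omega_1$ has finite positive measure.}

\pf Write $\Lambda$ as an ascending union of finitely generated subgroups $\Delta_j$. Let $D$ be a fundamental domain for $\Lambda$, normalised to have measure $1$, and let $\xi_j\in L^2(\Delta_j\backslash\Omega)$ be the characteristic function of its image. The continuous functions
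\[g\mapsto\langle g\xi_j,\xi_j\rangle=\vol(gD\cap\Delta_jD)\]
increase to $1$. By Dini's theorem they converge uniformly on compact subsets of $G_S$. As $G_S$ has property (T), some $L^2(\Delta_j\backslash\Omega)$ contains a non-zero $G_S$-invariant function $f$. Take $\Lambda_1=\Delta_j$ and $\Omega_1=\{|f|>\varepsilon\}$ for small $\varepsilon>0$.

\stat{Theorem 3.}{Let $K$ be a number field, $n\geq3$, and $\Lambda$ a countable group with $\Lambda\sim\PSL_n(K)$.

{\rm(a)} $\Lambda$ is not finitely generated.

{\rm(b)} If $\Lambda$ is simple then $\Lambda\cong\PSL_n(L)$, where $L$ is a number field with $\Aset_L\cong\Aset_K$.

In particular $\PSL_n(\Qset)$ is the only countable simple group in its class.}

\pf (a) Suppose that $\Lambda$ is finitely generated. Choose field embeddings $\iota_v:K_v\to\Cset$. The $\iota_v\rho_v$ are points of the affine variety $\mathrm{Hom}(\Lambda,\PGL_n(\Cset))$. By the Noetherian property there is an infinite set $S_0$ of places whose points have irreducible Zariski closure $R$.

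A proper algebraic subgroup of $\PGL_n(\Cset)$ fixes a line in some non-trivial irreducible representation. There are countably many such representations. For each of them, the $\sigma\in R$ which fix a line form a closed subset, and this subset is proper because it omits the $\iota_v\rho_v$. Now $R$ is not a countable union of proper closed subsets. So if one of the functions $\sigma\mapsto\tr\Ad\sigma(\lambda)$ were not constant on $R$, it would take a transcendental value at a Zariski dense $\sigma$. This is excluded by (i).

Therefore $\iota_vt_v$ is independent of $v\in S_0$. Its values are algebraic and lie in a finitely generated ring. By the Nullstellensatz they are integral over $\Zset[1/N]$ for some $N$. So $t_v$ is bounded for all but finitely many $v\in S_0$, which is a contradiction.

(b) Fix an infinite place $v_0$, and let $L$ be the number field generated by the values of $t=t_{v_0}$. By Vinberg's theorem \cite{V}, a Zariski dense subgroup of an adjoint semisimple group in characteristic zero is defined over its adjoint trace field. Since $\rho_{v_0}$ is injective, we may identify $\Lambda$ with a Zariski dense subgroup of $\bH(L)$, where $\bH$ is an $L$-form of $\PGL_n$.

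Let $T$ be the set of places $w$ of $L$ such that $\Lambda$ is unbounded in $\bH(L_w)$. For $w\in T$, Lemma 7 writes the inclusion of $\Lambda$ in $\bH(L_w)$ as $\theta_w\circ\varphi_w\circ\rho_{v(w)}$, and $t=\varphi_w\circ t_{v(w)}$. The image of $\varphi_w$ is a closed subfield containing $L$, so $\varphi_w:K_{v(w)}\to L_w$ is an isomorphism. The restriction of $\varphi_w^{-1}$ to $L$ sends $t(\lambda)$ to $t_{v(w)}(\lambda)$, and it determines $w$. So $w\mapsto v(w)$ is injective.

We show that it is surjective. Suppose that $v$ is not in its image, and take $\Lambda_1$, $\Omega_1$ from Lemma 8 with $S=\{v\}$. The group $\Lambda_1$ is integral outside a finite set $S_1$ of places of $L$, which we take to contain the infinite places. For $w\in S_1\cap T$ choose compact sets $C_w\subset G_{v(w)}$ so large that
\[\Omega_2=\{\omega\in\Omega_1:\Phi_{v(w)}(\omega)\in C_w\text{ for all }w\in S_1\cap T\}\]
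has positive measure. By (\ref{phi}) this set is $G_v$-invariant. The $\lambda\in\Lambda_1$ for which $\lambda\Omega_2$ meets $\Omega_2$ form a bounded subset of $\bH(L_w)$ for each $w\in S_1$. This follows from (\ref{phi}) if $w\in T$, and from the definition of $T$ otherwise. So there are finitely many such $\lambda$, and $\Omega_2$ has finite measure. But a $G_v$-invariant subset of $\Omega\cong G\times Y$ has measure $0$ or $\infty$. This contradiction proves surjectivity.

It follows that, above each prime, $L$ has at least as many places with completion $\Qset_p$ as $K$ has. Let the Galois group of a common normal extension act on the embeddings of $K$ and of $L$. By Chebotarev's theorem the two permutation characters satisfy $\chi_K\leq\chi_L$. Both have mean $1$, so they are equal, and $[K:\Qset]=[L:\Qset]$. Summing local degrees above each place of $\Qset$, we see that $T$ contains every place of $L$. Hence $\Aset_L\cong\Aset_K$.

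The $\theta_w$ show that $\bH$ splits at every place. So it is an inner form by Chebotarev's theorem, and $\bH\cong\PGL_n$ by the Hasse principle for central simple algebras. As $\Lambda$ is perfect, $\Lambda\subset\PSL_n(L)$. Use $\theta_w\circ\varphi_w$ to identify $G_{v(w)}$ with $G_w=\PSL_n(L_w)$, and let $U_w$ be the image of $\SL_n(\fo_w)$. Then (\ref{phi}) reads
\[\Phi_w(g\lambda\omega)=g_w\Phi_w(\omega)\lambda^{-1}.\]

It remains to show that $\Lambda$ is all of $\PSL_n(L)$. Let $S$ be a finite set of places of $L$ containing the infinite ones. Let $\fo_S$ be the ring of $S$-integers and $\Gamma_S$ the image of $\SL_n(\fo_S)$ in $G_S$. Take $\Lambda_1$, $\Omega_1$ from Lemma 8, and a finite $S_1\supset S$ with $\Lambda_1\subset\Gamma_{S_1}$. Choose cosets $a_wU_w$ such that
\[\Omega_3=\{\omega\in\Omega_1:\Phi_w(\omega)\in a_wU_w\text{ for all }w\in S_1\setminus S\}\]
has positive measure. This set is invariant under $G_S$ and under $\Lambda_3=\Lambda_1\cap\Gamma_S$, and the other elements of $\Lambda_1$ move it off itself. So $\Lambda_3\backslash\Omega_3$ has finite measure. The map $(\Phi_w)_{w\in S}$ pushes this measure forward to a non-zero finite invariant measure on $G_S/\Lambda_3$. Thus $\Lambda_3$ is a lattice in $G_S$, and $\Lambda\cap\Gamma_S$ has finite index in the discrete group $\Gamma_S$.

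Fix $i\neq j$, and let $\mathfrak{a}$ be the group of $x\in L$ such that the elementary matrix $e_{ij}(x)$ lies in $\Lambda$. Then $\mathfrak{a}\cap\fo_S$ has finite index in $\fo_S$ for every $S$. In particular $N\fo\subset\mathfrak{a}$ for some $N\geq1$, where $\fo$ is the ring of integers of $L$. For any multiple $M\geq1$ of $N$, the group $\fo[1/M]/N\fo$ is divisible, so it has no proper subgroup of finite index. Hence $\fo[1/M]\subset\mathfrak{a}$, and so $\mathfrak{a}=L$. The elementary matrices generate $\SL_n(L)$, and therefore $\Lambda=\PSL_n(L)$.

\begin{thebibliography}{FMW}\small
\bibitem[BF]{BF} U. Bader, A. Furman, Algebraic representations of ergodic actions and super-rigidity, arXiv:1311.3696.
\bibitem[BFS]{BFS} U. Bader, A. Furman, R. Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, Invent. Math. 194 (2013) 313--379.
\bibitem[BZ]{BZ} I. N. Bernstein, A. V. Zelevinsky, Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field, Russian Math. Surveys 31:3 (1976) 1--68.
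\bibitem[BH]{BH} A. Borel, G. Harder, Existence of discrete cocompact subgroups of reductive groups over local fields, J. Reine Angew. Math. 298 (1978) 53--64.
\bibitem[BT]{BT} A. Borel, J. Tits, Homomorphismes ``abstraits'' de groupes algébriques simples, Ann. of Math. 97 (1973) 499--571.
\bibitem[CK]{CK} G. Cornelissen, V. Karemaker, Hecke algebra isomorphisms and adelic points on algebraic groups, arXiv:1409.1385.
\bibitem[FMW]{FMW} D. Fisher, D. W. Morris, K. Whyte, Nonergodic actions, cocycles and superrigidity, New York J. Math. 10 (2004) 249--269.
\bibitem[F1]{F1} A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, Ann. of Math. 150 (1999) 1059--1081.
\bibitem[F2]{F2} A. Furman, On Popa's cocycle superrigidity theorem, Int. Math. Res. Not. (2007), arXiv:math/0608364.
\bibitem[Ga]{Ga} D. Gaboriau, Invariants $\ell^2$ de relations d'équivalence et de groupes, Publ. Math. IHÉS 95 (2002) 93--150.
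\bibitem[Gr]{Gr} M. Gromov, Asymptotic invariants of infinite groups, London Math. Soc. Lecture Note Ser. 182, Cambridge, 1993.
\bibitem[Ko]{Ko} K. Komatsu, On adele rings of arithmetically equivalent fields, Acta Arith. 43 (1984) 93--95.
\bibitem[MS]{MS} N. Monod, Y. Shalom, Orbit equivalence rigidity and bounded cohomology, Ann. of Math. 164 (2006) 825--878.
\bibitem[OW]{OW} D. Ornstein, B. Weiss, Ergodic theory of amenable group actions I, Bull. Amer. Math. Soc. 2 (1980) 161--164.
\bibitem[V]{V} E. B. Vinberg, Rings of definition of dense subgroups of semisimple linear groups, Math. USSR Izv. 5 (1971) 45--55.
\bibitem[Z]{Z} R. J. Zimmer, Ergodic theory and semisimple groups, Birkhäuser, 1984.
\end{thebibliography}
\end{document}
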